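# Exact Localization Exponent and Energy Growth in Nonanalytic Quantum Kicked Systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** The quantum rotor kicked by $V(q)=\sum n^{-\alpha}\sin nq$ is studied rigorously for $\alpha>3/2$, every nonzero kick strength, every Diophantine period and almost every quasi-momentum. A Floquet state that does not vanish at the singular point has weight $N^{2-2\alpha+o(1)}$ beyond momentum $N$. This exceeds the prediction of the envelope $|n|^{-2\alpha}$ by a full power of $N$. The threshold for finite energy of the Floquet states is therefore $\alpha=2$ rather than $3/2$. For $3/2<\alpha<2$ the time-averaged energy of a rotor started at rest grows at least as $t^{4-2\alpha-o(1)}$, although the spectrum is pure point.

## I. Introduction

In the kicked rotor, quantum interference stops the classical diffusion in momentum [1]. The effect is understood through its analogy with Anderson localization [2]. Bourgain proved it for weak analytic kicks [3]. Shi and Wen recently proved localization at all couplings for the nearest-neighbor version of the associated lattice model [4].

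A nonanalytic kick couples distant momenta. Liu, Cheng and Chen [5] studied kicks with Fourier coefficients $n^{-\alpha}$ and found numerically that the Floquet states have the envelope $|\phi_n|^2\sim|n|^{-2\alpha}$. Summing this envelope gives a divergent energy only for $\alpha\le3/2$, yet their simulations showed continued growth at $\alpha=1.52$ and $1.60$. Later numerical and field-theoretic work [6,7] related singular kicks to power-law random band matrices [8].

The rigorous results on power-law hopping closest to this problem are upper bounds for other models. They cover quasi-periodic operators with weak hopping [9] and independent random potentials, both at every disorder for $\alpha>3/2$ [10] and at strong disorder for $\alpha>1$ [11]. In the last case $\sum|n|^s|\phi_n|<\infty$ for $s<\alpha-1$. We know of no matching lower bound for a nonanalytic rotor, and of no proof that its energy grows at a Diophantine period.

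The purpose of this paper is to prove both. The heuristic is a resonance count, as in [12]. Among the $N$ states at momenta of order $N$, one has quasi-energy within about $1/N$ of that of a given Floquet state. Their coupling is $N^{-\alpha}$, so this state acquires weight $N^{2-2\alpha}$ after a time $t\sim N$. It then contributes $t^{4-2\alpha}$ to the energy. We justify the count for the deterministic model at every kick strength. That pure point spectrum can coexist with unbounded moments is known from specially constructed examples [13].

The proof uses Herman's subharmonicity argument [14], reflectionlessness in the spirit of Kotani [15], and the link between absolutely continuous spectrum and ballistic motion [16]. It also uses multiscale analysis with elimination of double resonances [17]. Weyl sums for traces of unitary powers are used in a similar way in [4].

Section II introduces the model and the basic estimates. Section III proves the upper bound on the eigenstates, which the later sections need. Section IV determines the exact exponent, and Sec. V treats energy diffusion. Section VI concludes.

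## II. Nonanalytic Model and Basic Estimates

With $\hbar=1$, the Hamiltonian is
$$H=\tfrac12(p+\beta)^2+kV(q)\sum_m\delta(t-mT),\qquad V(q)=\sum_{n\ge1}\frac{\sin nq}{n^\alpha}.$$
Here $\beta$ is the quasi-momentum of a kicked atom [18]; Ref. [5] takes $\beta=0$. Put $\tau=T/2$ and $b=T\beta$. Up to a constant phase, the Floquet operator on $\ell^2(\mathbb Z)$ is
$$U=U_b=KF,\qquad K=e^{-ikV(q)},\qquad F=e^{-i(\tau p^2+bp)}.\tag{1}$$
It is conjugate to the symmetric form used in [5] by a diagonal unitary.

Throughout, $\alpha>3/2$, $k\ne0$, and $\tau$ is Diophantine:
$$\operatorname{dist}(j\tau/\pi,\mathbb Z)\ge c\,j^{-\nu}\quad(j\ge1)$$
for some $c,\nu>0$. This holds for almost every $T$, and for the value $T=1$ of [5] by Mahler's theorem [19]. Positive constants $C,c$ may depend on $\alpha,k,\tau$ and on auxiliary exponents.

**Notation.** We write $e_n$ for the momentum basis and $\langle n\rangle=1+|n|$. The projection onto a set $I$ is $P_I$, its indicator vector is $1_I$, and $Q_N$ projects onto $|n|>N$. For operators, $\|\cdot\|$ is the Hilbert–Schmidt norm. For $\psi\in\ell^1$, the number $\psi(0)=\sum_n\psi_n$ is the value of the wave function at the singular point $q=0$.

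Let $\Pi(\cdot)$ be the spectral resolution of $U^{-1}$, so that $\Pi_z=\Pi(\{z\})$ projects onto $\ker(1-zU)$. Put $\mu_x=\langle e_x,\Pi(\cdot)e_x\rangle$ and $\mu_J=\sum_{x\in J}\mu_x$. Probability and expectation $\mathbb E$ refer to uniform $z$ on the unit circle and uniform $b\in[0,2\pi)$.

The shift $Se_n=e_{n+1}$ satisfies
$$S^{-x}U_bS^x=e^{-i(\tau x^2+bx)}U_{b+2\tau x}.\tag{2}$$
Translation therefore acts as the skew shift $(z,b)\mapsto(ze^{-i(\tau+b)},b+2\tau)$. This map preserves the uniform measure and is uniquely ergodic [20].

**Lemma 1.** Fix $\frac12<\sigma<\min(1,\alpha-1)$. Then
$$\hat K(n)=-ik\hat V(n)+O(\langle n\rangle^{-\alpha-\sigma}),\qquad \|(p-x)U^se_x\|\le C\langle s\rangle^2\quad(s\in\mathbb Z).\tag{3}$$

*Proof.* Consider the Banach space of sequences $a=\lambda_a\hat V+O(\langle n\rangle^{-\alpha-\sigma})$. For $|m|\le|n|/2$,
$$a(n-m)=\lambda_a\hat V(n)+O(\langle m\rangle^\sigma\langle n\rangle^{-\alpha-\sigma}),$$
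and $\sum\langle m\rangle^{\sigma-\alpha}<\infty$. Split a convolution into the ranges $|m|\le|n|/2$, $|n-m|<|n|/2$, and the rest, which contributes $O(\langle n\rangle^{1-2\alpha})$. This shows that convolution is a bounded product, with $\lambda_{a*a'}=\lambda_a\sum a'+\lambda_{a'}\sum a$. Since $\sum\hat V=V(0)=0$, the exponential series gives the first claim.

For a unit vector $\psi$, we have $V'\in L^2$ and $\|\psi\|_{L^\infty}^2\le C\|\langle p\rangle\psi\|$. Hence $\|pU^{\pm1}\psi\|\le\|p\psi\|+C\|\langle p\rangle\psi\|^{1/2}$. Iteration and (2) give the second claim. ∎

In particular, the energy is finite at every finite time.

**Local amplitudes.** Fix $0<\kappa<2\alpha-3$. For an interval $J$ define
$$[\psi]_J^2=\frac1{|J|}\sum_m\Big(1+\frac{\operatorname{dist}(m,J)}{|J|}\Big)^{-1-\kappa}|\psi_m|^2,\qquad[\psi]_y=[\psi]_{\{y\}}.$$
For an interval $\Lambda$ of length $L$, let $\Lambda_j$ be $\Lambda$ enlarged by $j$ sites on each side, $1\le j\le L/10$. Let $\Lambda^*$ be its enlargement by $L/5$ on each side. For disjoint intervals $J\subset\Lambda$ of length $\ell$, summing the weights gives
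$$\frac\ell L\sum_J[\psi]_J^2\le \frac CL\|P_{\Lambda^*}\psi\|^2+C\Big(\frac\ell L\Big)^\kappa[\psi]_\Lambda^2\le C[\psi]_\Lambda^2.\tag{4}$$

**Finite boxes.** For $I=[y_1,y_2)$ let $K_I$ be a unitary polar factor of $Z=P_IKP_I$ on $\ell^2(I)$, chosen consistently under translation. With $0\le r<1$ and $\epsilon=1-r$, put
$$U_I=K_IF,\quad G_I=(1-rzU_I)^{-1},\quad \Gamma_I=P_IK-K_IP_I,\quad X_I=\Gamma_I\,\omega_I(p)^{(1+\kappa)/2},$$
where $\omega_I(m)=\min_i\langle m-y_i\rangle$. For $m\in I$,
$$\|\Gamma_Ie_m\|=\|(1-|Z|)e_m\|\le\|(1-Z^*Z)e_m\|\le\|(1-P_I)Ke_m\|.$$
For $m\notin I$ we have $\Gamma_Ie_m=P_IKe_m$. Thus $\|\Gamma_Ie_m\|\le C\omega_I(m)^{1/2-\alpha}$, and $\|X_I\|\le C$.

Let $w=\rho z$ with $0\le\rho\le1$. Let $[\psi]_0<\infty$, and put $f=(1-wU)\psi$ and $[\psi]_{\partial I}=[\psi]_{y_1}+[\psi]_{y_2}$. Then
$$(1-wU_I)P_I\psi=P_If+w\Gamma_IF\psi,\qquad\|G_I\Gamma_IF\psi\|\le\|G_IX_I\|\,[\psi]_{\partial I}.\tag{5}$$

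**Lemma 2.** If $\epsilon\|G_IP_I\|\le1/4$, then
$$\|P_I\psi\|\le4\|G_IP_If\|+4\|G_IX_I\|[\psi]_{\partial I}.\tag{6}$$
If $\rho\ge r$, then
$$\|G_IP_If\|\le2\|P_I\psi\|+\|G_IX_I\|[\psi]_{\partial I}.\tag{7}$$

*Proof.* For (6), add $\epsilon wU_IP_I\psi$ to both sides of the identity (5) and invert $1-rwU_I$. Use $|1-ru|\le2|1-r\rho u|$ for $|u|=1$, and absorb the added term on the left. For (7), apply $G_I$ to (5) and use $|1-\rho u|\le2|1-ru|$. ∎

Equations (5)–(7) also hold with $K$ in place of $K_I$. In this *whole-line version*, $G_I$ becomes $G=(1-rzU)^{-1}$, and we write $\tilde X_I$ for $X_I$.

**Spectral densities.** For a vector or operator $X$ independent of $(z,b)$, with range in $\ell^2(I)$, define
$$D_I(X)=(1-r^2)\|G_IX\|^2=\sum_{s\in\mathbb Z}r^{|s|}z^s\operatorname{Tr}X^*U_I^sX.\tag{8}$$
This is the Poisson integral of a positive measure. For the Poisson integral $h$ at radius $r$ of any positive measure $\mu$,
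$$h(z)\le Ch(z')\ \ \text{if }|z-z'|\le\epsilon,\qquad \mu(O)\le C\int_{O^\epsilon}h\,dz.\tag{9}$$
Here $O^\epsilon$ is the $\epsilon$-neighborhood of $O$, and $dz$ is normalized arc length.

**Lemma 3.** (a) $\mathbb E D_I(X)=\|X\|^2$. For disjoint intervals $I,I'$ and any two radii,
$$\mathbb E[D_I(X)D_{I'}(X')]=\|X\|^2\|X'\|^2.$$

(b) Let $I\subset[-\ell,\ell]$. For all $z,b$ and every interval $W$,
$$\Big|\frac1{|W|}\sum_{x\in W}D_{I+x}(S^xX)-\|X\|^2\Big|\le C\ell\,\epsilon^{-C}|W|^{-c}\|X\|^2,$$
with $C,c$ depending only on $\tau$.

*Proof.* As a function of $b$, $\operatorname{Tr}X^*U_I^sX$ is a trigonometric polynomial. Its frequencies lie in $-s\operatorname{conv}I$, and its coefficients are bounded by $\|X\|^2$.

In (a), the $z$-average pairs $s$ with $-s$. For $s\neq0$ the $b$-average of such a pair vanishes, because the intervals are disjoint.

In (b), by (2), each term with $s\ne0$ contains the average over $W$ of $e^{-is\tau x^2+i\theta x}$ for some real $\theta$. By van der Corput's inequality its squared modulus is at most $C/H+C(|s|H)^\nu/|W|$ for $1\le H\le|W|$. Take $H\asymp|W|^{1/(\nu+1)}$ and sum over the frequencies and over $s$. ∎

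## III. Eigenstates

**Theorem 1.** For almost every $b$, the operator $U$ has pure point spectrum, and every eigenvector satisfies $\|Q_N\phi\|^2\le N^{2-2\alpha+o(1)}$.

We first exclude absolutely continuous spectrum. We then show that solutions are small at most sites, and that the quasi-energies are evenly distributed almost down to the level spacing. Together these facts control distant resonances.

### A. Singular spectrum

Let $P_-$ project onto $n<0$, and let $P_+=1-P_-$. Consider the unitary $B=(r-zU)(1-rzU)^{-1}$. Let $\varsigma\le1$ be the infimum of $\|P_-B\xi\|$ and $\|P_-B^*\xi\|$ over unit vectors $\xi=P_-\xi$.

**Lemma 4.** $\mathbb E\log(1/\varsigma)\le C$, uniformly in $r$.

*Proof.* Let $W$ be the compression of $zU$ to $[-R,R)$. Then $B_R=(r-W)(1-rW)^{-1}$ is a contraction, and
$$\det(P_-B_RP_-)=\frac{\det[(1-rW)P_++(r-W)P_-]}{\det(1-rW)}.$$
The logarithm of the modulus of the denominator has zero $z$-average.

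Put $\zeta=e^{-ib/2}$ with $b\in[0,4\pi)$, and $z'=z/\zeta$. These are independent and uniform. Column $n$ of $W$ is $z'\zeta^{2n+1}e^{-i\tau n^2}$ times column $n$ of the compression of $K$.

In the numerator, multiply each column $n<0$ by $\zeta^{|2n+1|}$. This leaves the modulus unchanged and produces a polynomial in $\zeta$. At $\zeta=0$ its modulus is $|\det T_R|$, where $T_R$ is the $R\times R$ Toeplitz matrix with symbol $K$. Subharmonicity gives
$$\mathbb E\log|\det P_-B_RP_-|\ge\log|\det T_R|.$$
The strong Szegő theorem [21] applies because $\sum|\hat V(n)|+\sum|n||\hat V(n)|^2<\infty$. It states that
$$\det T_R\to\exp\Big(-k^2\sum_{n\ge1}n|\hat V(n)|^2\Big)>0.$$
The least singular value of a contraction is at least the modulus of its determinant. Since $B_R\to B$ and $B_R^*\to B^*$ strongly, Fatou's lemma finishes the proof. ∎

**Lemma 5.** For almost every $b$, $U_b$ has no absolutely continuous spectrum.

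*Proof.* We first construct the asymptotic velocity. Let $\mathcal A$ be the von Neumann algebra of bounded measurable families with $S^{-1}A_bS=A_{b+2\tau}$. It has the finite trace $\mathbb E\langle e_0,Ae_0\rangle$. The map $A\mapsto Ae_0$ identifies $L^2(\mathcal A)$ with $\mathcal H=L^2(db;\ell^2)$. A self-adjoint element of $L^2(\mathcal A)$ is a self-adjoint operator affiliated with $\mathcal A$, with core $\mathcal Ae_0$ [22].

Conjugation by $U$ preserves $\mathcal A$ and its trace, and $U^{-1}pU-p=-kF^{-1}V'F$ lies in $L^2(\mathcal A)$. Put $p(t)=U^{-t}pU^t$. By the mean ergodic theorem,
$$(p(t)-p)/t\to v\quad\text{in }L^2(\mathcal A)\quad\text{as }t\to\pm\infty,$$
where $v$ commutes with $U$.

The vectors $Ae_0$ with $A$ of finite range also form a core for $v$. Indeed, the Fejér means $A_n$ of $A\in\mathcal A$ are uniformly bounded and converge to $A$ in $L^2$. Truncating $v$ then gives $vA_n\to vA$ in $L^2$. On this core $p(t)/t\to v$, so the convergence holds in the strong resolvent sense.

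Suppose the lemma fails. Applying spectral projections of $v$ and of $U_b$, we find $0\ne\psi\in\mathcal H$ whose spectral measures have densities bounded by $1$, and which lies in one of the subspaces $v=0$, $v>0$, $v<0$.

The density bound and Parseval's identity give $\sum_s|\langle e_n,U^s\psi_b\rangle|^2\le1$ for each $n$. Hence
$$\frac1t\sum_{s<t}\|P_{[-\delta t,\delta t]}U^s\psi\|^2\le2\delta+\frac1t.$$
If $v\psi=0$, the left side tends to $\|\psi\|^2$ for every $\delta>0$, which is impossible.

Suppose $v>0$ on $\psi$. Then $P_-U^s\psi\to0$ and $P_+U^{-s}\psi\to0$ in $\mathcal H$ as $s\to+\infty$. Put
$$\xi=\sum_{s\ge0}(r\bar z)^sU^{-s}\psi,\qquad\text{so that}\qquad B\xi=-zU\sum_{s\ge0}(rz)^sU^s\psi.$$
As $r\to1$, the quantity $(1-r^2)\|\xi\|^2$ converges almost everywhere to the spectral density. This density is positive on a set of positive measure. By Parseval's identity,
$$(1-r^2)\,\mathbb E\big(\|P_+\xi\|^2+\|P_-B\xi\|^2\big)\to0.$$
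Since $\varsigma\|P_-\xi\|\le\|P_-B\xi\|+\|P_+\xi\|$, we get $\varsigma\to0$ in measure on that set. This contradicts Lemma 4. For $v<0$ use instead $\varsigma\|P_-B\xi\|\le\|P_-\xi\|+\|P_+B\xi\|$. ∎

### B. Solutions are small at most sites

Let $\gamma(\ell)$ be the least constant with the following property. For all $b$, $|w|\le1$, $\psi$ with $[\psi]_0<\infty$, and intervals $J$ of length $\ell$, at least 80% of the sites $y\in J$ satisfy
$$[\psi]_y\le\gamma(\ell)[\psi]_J+\ell\sup_{3J}|f|,\qquad f=(1-wU)\psi.$$
Here $3J$ is the concentric interval of triple length. By (4), $\gamma\le C$.

Put $R_I=D_I(P_I)/|I|+D_I(X_I)$. Given $A\ge1$ and an interval $\Lambda$ of length $L$, take $\epsilon=1/(AL)$ and let $R(\Lambda)$ be the average of $R_{\Lambda_j}$ over $j$. Call $\Lambda$ *nonresonant* if $R(\Lambda)\le A/200$.

**Lemma 6.** If $\Lambda$ is nonresonant and $\ell\le L/100$, then some $I=\Lambda_j$ has $R_I\le A/20$ and
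$$\|P_I\psi\|\le4\|G_IP_If\|+CA\gamma(\ell)\Big(\|P_{\Lambda^*}\psi\|+(\ell/L)^{\kappa/2}L^{1/2}[\psi]_\Lambda\Big)+CA\ell L^{1/2}\sup_{\Lambda^*}|f|.$$
This remains true if nonnegative terms are added to $R_I$.

*Proof.* At least 90% of the $j$ have $R_{\Lambda_j}\le A/20$. For these, (6) applies and $\|G_IX_I\|\le AL^{1/2}$.

Divide the range of each endpoint into intervals $J$ of length $\ell$, leaving out at most 10% of it. For 90% of these $J$, the value $[\psi]_J^2$ is at most ten times its average, which is bounded by (4). So the definition of $\gamma$ gives the required bound on $[\psi]_y$ for more than 60% of the positions of each endpoint. Some $j$ meets all three conditions. ∎

**Lemma 7.** There is $c_1>0$ such that $\gamma(\ell)\le C\ell^{-c_1}$.

*Proof.* Let $\Lambda(x)$ be the interval of length $L$ centered at $x$, and let $W$ be an interval with $|W|\ge100L$.

*Step 1: from boxes to sites.* Suppose that 95% of the $x\in W$ satisfy
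$$L^{-1/2}\|P_{\Lambda(x)}\psi\|\le g[\psi]_{\Lambda(x)}+h.\tag{10}$$
We claim that 80% of the $y\in W$ satisfy
$$[\psi]_y\le C(g+L^{-\kappa/2})[\psi]_W+Ch.$$
Choose $x$ uniformly in $W$, and $y$ uniformly in the middle half of $\Lambda(x)$. By (4) and Markov's inequality, each of the bounds
$$[\psi]_{\Lambda(x)}\le C[\psi]_W,\qquad[\psi]_y\le CL^{-1/2}\|P_{\Lambda(x)}\psi\|+CL^{-\kappa/2}[\psi]_{\Lambda(x)}$$
holds with probability at least $0.95$. Also $y\in W$ with probability at least $0.99$, and each site has probability at most $1/|W|$. The claim follows.

*Step 2: $\gamma\to0$.* Let $Y_y=[P_{[y,\infty)},K]\langle p-y\rangle^{(1+\kappa)/2}$. This operator is Hilbert–Schmidt, and $\|G\tilde X_I\|\le\|GY_{y_1}\|+\|GY_{y_2}\|$. By Lemma 5, $(1-r^2)\|GY_0\|^2$ is the Poisson integral of a singular measure, so it tends to zero almost everywhere.

Fix $\theta>0$ and take $\epsilon=1/(AL)$. Consider the conditions
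$$\epsilon\|GP_{\Lambda(x)^*}\|<\tfrac14,\qquad \epsilon\|G\tilde X_{\Lambda(x)_j}\|^2<\theta\ \text{ for at least half of the }j.$$
Since $\mathbb E\,\epsilon^2\|GP_{\Lambda(x)^*}\|^2\le2/A$, they hold with probability above $0.96$ when $A$ is a large absolute constant and $L$ is large. They define an open set of $(z,b)$. By unique ergodicity, they hold for 95% of the $x$ in every sufficiently long $W$, uniformly in $(z,b)$.

For such $x$, choose an admissible $I=\Lambda(x)_j$ with $[\psi]_{\partial I}\le C[\psi]_{\Lambda(x)}$. The whole-line version of (6) gives (10) with $g=C\theta^{1/2}$ and $h=CL\sup_{3W}|f|$. Hence $\limsup\gamma\le C(\theta^{1/2}+L^{-\kappa/2})$, and so $\gamma\to0$.

*Step 3: a polynomial rate.* Fix an integer $n$, and put $L=\ell^2$ and $A=C'n$ with $C'$ large. Consider the intervals $\Lambda^i(x)$ of length $2^iL$ centered at $x$, for $0\le i\le n$.

By Lemma 3(b) there is an integer $C_0\ge3$, independent of $n$, with the following property. If $\ell$ is large in terms of $n$ and $|W|\ge\ell^{C_0}$, each $R(\Lambda^i(x))$ has average at most $C$ over $x\in W$. So for 95% of the $x\in W$ all these intervals are nonresonant.

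For such $x$, put $u_i=L^{-1/2}\|P_{\Lambda^i(x)}\psi\|$. Lemma 6 gives
$$u_i\le C_n\gamma(\ell)\big(u_{i+1}+\ell^{-\kappa/2}[\psi]_{\Lambda(x)}\big)+C_nL\sup_{3W}|f|.$$
Iterate this, use $u_n\le C_n[\psi]_{\Lambda(x)}$, and apply Step 1. The result is
$$\gamma(\ell')\le C_n\big(\gamma(\ell)^n+\ell^{-\kappa/2}\big)\qquad(\ell'\ge\ell^{C_0}).\tag{11}$$

Take $n=C_0+1$ and define $c$ by $\ell_0^c=2C_n$. For large $\ell_0$, we have $nc\le\kappa/2$ and, by Step 2, $\gamma(\ell_0)\le\ell_0^{-c}$. If $\ell\ge\ell_0$ and $\gamma(\ell)\le\ell^{-c}$, then (11) gives $\gamma(\ell')\le\ell^{-cC_0}$ for all $\ell'\ge\ell^{C_0}$. Induction proves the lemma with $c_1=c/C_0$. ∎

### C. Distribution of quasi-energies

Let $X$ be either the identity operator or the constant sequence $\mathbf 1$. Put $\xi=GX=\sum_{s\ge0}(rzU)^sX$. For $X=\mathbf 1$ the series converges in $\ell^\infty$ by (3). Define
$$a_J=(1-r^2)\|P_J\xi\|^2/|J|,\qquad d_J=D_J(P_JX)/|J|.$$

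**Lemma 8.** For every $\eta\in(0,1)$ there are $C,c$ such that
$$\mathbb E|a_J-1|+\mathbb E|d_J-1|\le C\epsilon^c\qquad\text{whenever }\epsilon\ge|J|^{-1+\eta}.$$

*Proof.* Write $\ell=|J|$. We first check that $\mathbb E\|P_{\{x\}}\xi\|^2=(1-r^2)^{-1}$. For the identity this is Parseval's identity. For $\mathbf 1$, (3) gives $\|U^s1_J-P_JU^s\mathbf 1\|=O(\log\ell)$ at fixed $s$. Since $\|U^s1_J\|^2=\ell$, (2) implies $\mathbb E|(U^s\mathbf 1)_x|^2=1$, and Parseval's identity applies again. Thus $\mathbb Ea_J=\mathbb Ed_J=1$.

Apply (5) to the columns of $\xi$, with $w=rz$. The Cauchy–Schwarz inequality gives
$$\mathbb E\Big[\Big(\frac{1-r^2}\ell\Big)^{1/2}\|P_J\xi-G_JP_JX\|\Big]\le C(\epsilon\ell)^{-1/2}.\tag{12}$$
The same holds with $G$ in place of $G_J$. In particular, $\mathbb E|\sqrt{a_J}-\sqrt{d_J}|\le C(\epsilon\ell)^{-1/2}$.

Put $\Delta(\ell,\epsilon)=\mathbb E|a_J-1|$, which by (2) does not depend on the position of $J$. Since $\mathbb E|d_J-1|=2\mathbb E(1-d_J)_+$,
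$$\delta:=\mathbb E|d_J-1|\le\Delta(\ell,\epsilon)+C(\epsilon\ell)^{-1/2}.\tag{13}$$

We now refine the resolution to $\epsilon/M$, with $M\ge2$, and mark the new quantities by primes. Comparison of Poisson kernels gives $d'_J\le CMd_J$. Also, $d_J$ is the Poisson integral of $d_J'\,dz$ at a radius within $\epsilon$ of $1$.

Let $O=\{d_J>C'\}$, with $C'$ so large that $d_J>2$ on $O^\epsilon$. By (9), $\int_Od'_J\,dz\le C\int|d_J-1|\,dz$. Hence, for a suitable constant $C''$, the truncation $\tilde d_J=\min(d'_J,C''M)$ satisfies $\mathbb E(d'_J-\tilde d_J)\le C\delta$. Using (12) at the new resolution,
$$\mathbb E|a_J'-d_J'|=2\mathbb E(d'_J-a'_J)_+\le C\delta+CM^{1/2}(\epsilon\ell/M)^{-1/2}.$$

Take $n$ consecutive intervals $J$ of length $\ell$. By Lemma 3(a), $\mathbb E\tilde d_J\tilde d_{J'}\le1$ for $J\ne J'$, while $\mathbb E\tilde d_J^2\le CM$. Therefore
$$\mathbb E\Big(\frac1n\sum_J\tilde d_J-1\Big)^2\le C\delta+\frac{CM}n.$$
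The value of $a'$ for the union is the average of the $a'_J$. Since $\Delta\le2$, we obtain
$$\Delta(n\ell,\epsilon/M)\le C\big[\Delta(\ell,\epsilon)+M(\epsilon\ell)^{-1/2}+M/n\big]^{1/2}.\tag{14}$$

Fix an integer $m\ge8/\eta$. For the target value of $\epsilon$, which we may assume small, take $M=\epsilon^{-1/m}$ and $n=\lceil M^{1+1/m}\rceil$. Start from $\Delta(\lceil M^3\rceil,1)=0$ and apply (14) $m$ times. At every step the last two terms are at most $M^{-1/2}$ and $M^{-1/m}$. We reach $\Delta(\ell_*,\epsilon)\le C\epsilon^c$ with $\ell_*\le C\epsilon^{-1-\eta/2}$.

For $\ell\ge\epsilon^{-1-\eta}$, subdivision gives $\Delta(\ell,\epsilon)\le\Delta(\ell_*,\epsilon)+2\ell_*/\ell$. Together with (13), this proves the lemma. ∎

This lemma transfers estimates from Lebesgue measure to spectral measure. Let $O=O_b$ be a measurable family of subsets of the circle. When $X$ is the identity, $|J|a_J$ is the Poisson integral of $\mu_J$. By (9),
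$$\mathbb E\mu_{[-L,L]}(O)\le CL\big(\mathbb E|O^\epsilon|+\epsilon^c\big)\qquad(\epsilon\ge L^{-1+\eta}).\tag{15}$$
Let $O(x)$ be the translate of $O$ by $x$ under (2). Averaging over the position of the origin gives
$$\mathbb E\mu_0\Big(\bigcap_{|x|\le L}O(x)\Big)\le\frac{\mathbb E\mu_{[-L,L]}(O)}{2L+1}.\tag{16}$$

### D. Power-law localization

We first describe how the central part of a state drives a distant box. Let $I=[y_1,y_2)\subset\{4N\le|n|\le20N\}$ and $v_m=P_I\hat V(\cdot-m)$. Put
$$\Theta_I=\frac{D_I(1_I)}{|I|}+\frac{N^{2\alpha+1}}{|I|}\Big[\frac{D_I(v_0-\hat V(y_1)1_I)}{|I|}+\sum_{|m|\le2N}D_I(v_{m+1}-v_m)\Big].$$
The increments of $\hat V$ here are $O(N^{-\alpha-1})$, so $\mathbb E\Theta_I\le C$. Telescoping gives, for $|m|\le2N$,
$$D_I(v_m-\hat V(y_1)1_I)\le2(|I|+|m|)\,|I|\,N^{-2\alpha-1}\Theta_I.$$
We bound the remainder in (3) using the fact that $G_I$ has operator norm at most $1/\epsilon$. For $\varphi$ supported in $[-2N,2N]$ this yields
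$$\begin{aligned}&\big\|G_IP_IK\varphi+ik\hat V(y_1)\varphi(0)G_I1_I\big\|\\&\qquad\le C\Big(\frac{|I|}\epsilon\Big)^{1/2}N^{-\alpha}\sum_m|\varphi_m|\Big[\Big(\Theta_I\frac{|I|+|m|}N\Big)^{1/2}+\epsilon^{-1/2}N^{-\sigma}\Big].\end{aligned}\tag{17}$$

Fix $0<\eta<\min(c_1/4,\alpha-3/2,1)$. For $N$ a large power of two, put
$$A=N^\eta,\qquad\Lambda^0=[-N,N],\qquad\Lambda^\pm=\pm[7N,17N].$$
For $\Lambda^\pm$, add $\Theta_I$ to $R_I$ in the definition of nonresonance.

Call $z$ *$M$-regular about $x$* if, for every dyadic $N\ge M$, there is $x'$ with $|x'-x|\le N$ such that both $x'+\Lambda^+$ and $x'+\Lambda^-$ are nonresonant. We always take $M$ large.

We use the generalized eigenfunction expansion [23] for the Hilbert–Schmidt weight $\langle p\rangle^{-(2+\kappa)/4}$. It provides a measure $\varrho$ and sequences $\psi^{z,i}$ such that
$$\mu_x(dz)=\sum_i|\psi_x^{z,i}|^2\varrho(dz),\qquad \langle p\rangle^{-(2+\kappa)/4}\psi^{z,i}\in\ell^2.$$
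These sequences solve $(1-zU)\psi=0$, because the rows of $U$ lie in the dual weighted space.

**Lemma 9.** $\mathbb E\,\mu_x\{z\text{ is not }M\text{-regular about }x\}\le CM^{-c}$.

*Proof.* By (16) and summation over dyadic $N$, it suffices to bound by $CN^{1-c}$ the expected $\mu_{\Lambda^0}$-measure of the set where $\Lambda^+$ or $\Lambda^-$ is resonant. We cover this set by two sets.

The first is the set where $\Lambda^0$ is nonresonant. There Lemmas 6 and 7, with $\ell\asymp N$, give
$$\|P_{\Lambda^0}\psi^{z,i}\|^2\le CA^2N^{1-2c_1}[\psi^{z,i}]^2_{\Lambda^0}.$$
Sum over $i$ and integrate against $\varrho$. This set has $\mu_{\Lambda^0}$-measure at most $CA^2N^{1-2c_1}$.

The second is the set $O$ where $\Lambda^0$ and one of $\Lambda^\pm$ are resonant. Let $\epsilon=1/(A|\Lambda^+|)$. By (9), on $O^\epsilon$ we have
$$R(\Lambda^0)\big(R(\Lambda^+)+R(\Lambda^-)\big)\ge cA^2.$$
Lemma 3(a) gives $\mathbb E|O^\epsilon|\le CA^{-2}$. For $\epsilon_1=A^{1/2}/N$ it follows that
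$$\mathbb E|O^{\epsilon_1}|\le C(\epsilon_1/\epsilon)A^{-2}\le CA^{-1/2}.$$
Now apply (15). ∎

**Lemma 10.** Let $z$ be $M$-regular about $0$, and let $0\le\rho\le1$. Suppose that $(1-\rho zU)\psi\in\mathbb Ce_0$ and $\langle p\rangle^{-(2+\kappa)/4}\psi\in\ell^2$. Then $\psi\in\ell^2$. With $c_2=\alpha-3/2-\eta>0$,
$$\|Q_N\psi\|\le CM^\alpha N^{1-\alpha+\eta}\|\psi\|,\qquad\|Q_N\psi\|_{\ell^1}\le CM^\alpha N^{-c_2}\|\psi\|.\tag{18}$$

*Proof.* Let $s_N$ be the norm of $\psi$ on $N\le|n|<2N$. For dyadic $N\ge M$, apply Lemma 6 to $Q_N\psi$ on $x'+\Lambda^\pm$, with $\ell=\lfloor N^{1/2}\rfloor$. These two intervals cover $8N\le|n|<16N$.

On their enlargements, $f=\rho zK\varphi$ with $\varphi=F(1-Q_N)\psi$. Thus $|f|\le CN^{-\alpha}\|\varphi\|_{\ell^1}$ there. Equation (17), translated by $x'$, gives $\|G_IP_If\|\le CAN^{1-\alpha}\|\varphi\|_{\ell^1}$. Therefore
$$s_{8N}\le CN^{1-\alpha+\eta}\sum_{|m|\le N}|\psi_m|+CN^{-c_1/4}\Big(\sum_{N'\ge N}(N/N')^{1+\kappa}s_{N'}^2\Big)^{1/2},$$
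where $N'$ is dyadic.

Suppose $s_N\le C_*N^a$ and $|\psi_0|\le C_*$, with $a<(1+\kappa)/2$ and $a\ne-1/2$. The inequality then improves $a$ to
$$\max(1-\alpha+\eta,\ a-c_2,\ a-c_1/4).$$
Starting from $a=(2+\kappa)/4$, finitely many steps reach $1-\alpha+\eta$. The value $-1/2$ can be avoided by taking a smaller step. Hence $\psi\in\ell^2$.

Now restart from $s_N\le\|\psi\|$. At each step the scales $N\le16M$ require a constant of at most $CM^\alpha\|\psi\|$. Summing over dyadic scales gives (18). ∎

*Proof of Theorem 1.* Take a sequence $\eta\to0$. By Lemma 9, for almost every $b$ and every $x$, $\mu_x$-almost every $z$ is $M$-regular about $x$ for some $M$. By Lemma 10 its generalized eigenfunctions lie in $\ell^2$. So every $\mu_x$ is pure point. Every $z$ with $\Pi_z\ne0$ is an atom of some $\mu_x$, so (18), translated by $x$, applies to every eigenvector. ∎

## IV. Localization Exponent

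We now show that the exponent in Theorem 1 is attained.

**Theorem 2.** For almost every $b$ the following hold.

(a) Every eigenvector with $\phi(0)\ne0$ satisfies
$$\sum_{|n|>N}|\phi_n|^2=N^{2-2\alpha+o(1)}.$$

(b) There is $z$ such that $\phi=\Pi_ze_0$ has $\phi(0)\ne0$.

Thus for $\alpha>2$ all Floquet states have finite energy, while for $3/2<\alpha<2$ the states in (a) have infinite energy. For these states no bound $|\phi_n|^2\le C|n|^{-a}$ holds with $a>2\alpha-1$. In particular, the numerical envelope $|n|^{-2\alpha}$ is not an upper bound.

Part (a) follows from Theorem 1, translation by (2), and the case $\psi^N=\phi$ of the next lemma. The general case is needed in Sec. V.

**Lemma 11.** For almost every $b$ and every atom $z$ of $\mu_0$, the following holds. For dyadic $N$ let
$$(1-\rho_NzU)\psi^N\in\mathbb Ce_0,\qquad1-1/N\le\rho_N\le1.$$
Suppose that $\psi^N\to\phi\in\ker(1-zU)$ in $\ell^2$, and that $\phi(0)\ne0$. Then $\|Q_N\psi^N\|^2\ge N^{2-2\alpha-o(1)}$.

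*Proof.* Fix one admissible exponent in Lemma 10, and hence $c_2$. By Lemma 9 we may assume that $z$ is $M$-regular about $0$. By (18), $\psi^N\to\phi$ in $\ell^1$. Put $\varphi^N=F(1-Q_N)\psi^N$. Since $\phi=zKF\phi$ and $K(0)=1$,
$$\varphi^N(0)\to\bar z\phi(0)\ne0.$$

Now take $\eta>0$ small compared with $\min(c_2,1)$, and put
$$L=\lfloor N^{1-\eta}\rfloor,\qquad\epsilon=L^{-1+\eta},\qquad\Lambda=[8N,8N+L).$$
Call a box $I$ *good* if
$$D_I(1_I)\ge c_*|I|,\qquad D_I(X_I)\le\epsilon L,\qquad\Theta_I\le N^{\eta/2}.$$
Let $O$ be the set of $z$ for which fewer than half of the $\Lambda_j$ are good.

Choose the constant $c_*$ small. By (9), at each point of $O^\epsilon$ at least half of these boxes satisfy one of
$$D_I(1_I)<|I|/2,\qquad D_I(X_I)>cL^\eta,\qquad\Theta_I>cN^{\eta/2}.$$
Each event has probability at most $CN^{-c}$, by Lemma 8 or by Markov's inequality. Hence $\mathbb E|O^\epsilon|\le CN^{-c}$.

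Apply (15), (16) and the Borel–Cantelli lemma. For almost every $b$, every atom $z$ of $\mu_0$ and all large dyadic $N$, there is $|x'|\le L$ such that at least half of the boxes $x'+\Lambda_j$ are good. Among them choose $I$ with
$$[Q_N\psi^N]_{\partial I}\le CL^{-1/2}\|Q_N\psi^N\|.$$
We have $\|G_IX_I\|^2\le L$ and $\rho_N\ge r$. So (7), applied to $Q_N\psi^N$, gives
$$\|G_IP_IK\varphi^N\|\le C\|Q_N\psi^N\|.$$

In (17), translated by $x'$, the term containing $G_I1_I$ has norm at least $c|\phi(0)|(L/\epsilon)^{1/2}N^{-\alpha}$. Split the sum on the right of (17) at $|m|=L$ and use (18). That sum is
$$O\big(N^{-\eta/4}+N^{\eta/4}L^{-c_2}+N^{1/2-\sigma}\big)=o(1).$$
Therefore
$$\|Q_N\psi^N\|^2\ge c|\phi(0)|^2L^{2-\eta}N^{-2\alpha}\ge c|\phi(0)|^2N^{2-2\alpha-3\eta}.$$
Let $\eta\to0$ along a sequence. ∎

Formally, part (b) follows from $\sum_z(\Pi_ze_0)(0)=e_0(0)=1$. However, the expansion of $e_0$ is only known to converge in $\ell^2$, so a separate argument is needed.

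*Proof of Theorem 2(b).* Let $\mathcal B$ be the set of $b$ for which the claim fails, and let $|\mathcal B|$ be its normalized measure. Put $\Lambda=[-N,N]$, and let $\chi$ be the indicator of $\{x\in\Lambda:b+2\tau x\in\mathcal B\}$. By (2),
$$(\Pi_z\chi)(0)=0\ \text{ for all }z,\qquad\mathbb E\langle1_\Lambda,\chi\rangle=|\mathcal B||\Lambda|.\tag{19}$$

Put $M=N^{c_2/(4\alpha)}$. Let $\mathcal G$ be the set of $z$ with $\Pi_z\neq0$ that are $M$-regular about some $x$ with $|x|\le N-N^{1/2}$. By Lemma 9, for some $c_3\in(0,1)$,
$$\mathbb E\mu_\Lambda(\mathcal G^c)\le CN^{1-c_3}.\tag{20}$$

By (18), a unit eigenvector with $z\in\mathcal G$ has $\ell^1$-norm at most $CN^{-c_2/4}$ outside $\Lambda$. Bessel's inequality then gives $\#\mathcal G\le2|\Lambda|$ for large $N$. By (19), the sum of $\Pi_z\chi$ over $\Lambda$ is minus its sum over the complement. Hence
$$|\langle1_\Lambda,\Pi(\mathcal G)\chi\rangle|\le CN^{-c_2/4}\sum_{z\in\mathcal G}\|\Pi_z\chi\|\le CN^{1-c_2/4}.\tag{21}$$

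It remains to show that $\mathbb E\|\Pi(\mathcal G^c)1_\Lambda\|^2=o(N)$. Take $\epsilon=N^{-1+c_3/2}$, and put
$$u=G1_\Lambda,\qquad h=(1-r^2)\|u\|^2/|\Lambda|.$$
Lemma 8 and the whole-line version of (12) show that, in probability,
$$h\to1,\qquad\epsilon\|(1-P_\Lambda)u\|^2/|\Lambda|\to0.$$
Since $\mathbb Eh=1$, the variables $h$ are uniformly integrable.

The spectral theorem and $\int|1-rz|^{-4}dz\ge c\epsilon^{-3}$ give
$$\frac{\mathbb E\|\Pi(\mathcal G^c)1_\Lambda\|^2}{|\Lambda|}\le C\,\mathbb E\,\frac{\epsilon^3\|\Pi(\mathcal G^c)Gu\|^2}{|\Lambda|}.$$
The integrand on the right is at most $h$. It is also at most
$$2\epsilon^2\|\Pi(\mathcal G^c)GP_\Lambda\|^2\,h+2\epsilon\|(1-P_\Lambda)u\|^2/|\Lambda|.$$
By (20), $\mathbb E\,\epsilon^2\|\Pi(\mathcal G^c)GP_\Lambda\|^2\le\epsilon\,\mathbb E\mu_\Lambda(\mathcal G^c)\to0$. So the integrand tends to zero in probability, and by uniform integrability also in mean.

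Together with (21) and $\|\chi\|^2\le|\Lambda|$, this gives $\mathbb E\langle1_\Lambda,\chi\rangle=o(N)$. By (19), $|\mathcal B|=0$. ∎

## V. Energy Diffusion

Start the rotor in the state $e_0$, and let $E(t)=\frac12\|pU^te_0\|^2$.

**Theorem 3.** For almost every $b$ and every $a>0$,
$$\frac1t\sum_{s<t}\sum_n|n|^a|(U^se_0)_n|^2\ge t^{\,a+2-2\alpha-o(1)}\qquad(t\to\infty).$$
In particular, for $3/2<\alpha<2$ and every $k\ne0$,
$$\frac1t\sum_{s<t}E(s)\ge t^{\,4-2\alpha-o(1)}.$$

*Proof.* Take $z$ from Theorem 2(b). For dyadic $N$ put
$$\rho_N=1-\frac1N,\qquad\psi^N=\frac1N\sum_{s\ge0}(\rho_NzU)^se_0.$$
Then $(1-\rho_NzU)\psi^N=e_0/N$, and $\psi^N\to\Pi_ze_0$ in $\ell^2$. By convexity and Lemma 11,
$$\frac1N\sum_{s\ge0}\rho_N^s\|Q_NU^se_0\|^2\ge\|Q_N\psi^N\|^2\ge N^{2-2\alpha-o(1)}.$$
Given $\eta\in(0,1)$ and large $t$, choose $N$ with $t^{1-\eta}/2<N\le t^{1-\eta}$. The terms $s\ge t$ contribute at most $e^{-t^\eta}$. Hence
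$$\frac1t\sum_{s<t}\|Q_NU^se_0\|^2\ge t^{-\eta}N^{2-2\alpha-o(1)}.$$
Multiply by $N^a$ and let $\eta\to0$. ∎

Theorem 3 excludes a null set of quasi-momenta. A weaker statement holds without exceptions, and so covers the parameters $b=0$, $T=1$ of [5].

**Theorem 4.** There is $\alpha_0>3/2$, depending only on $\tau$, such that $\sup_tE(t)=\infty$ for $3/2<\alpha<\alpha_0$, every $k\ne0$ and every $b$.

*Proof.* Suppose $E$ is bounded. The forward orbit of $e_0$ is then precompact, so $e_0$ lies in the pure point subspace. Each $\Pi_ze_0$ has finite energy, being a limit of time averages.

The sequence $(U^se_0)(0)$ is the uniform limit of the almost periodic sequences $\langle1_{[-L,L]},U^se_0\rangle$. It is therefore almost periodic, with Fourier–Bohr coefficients $(\Pi_ze_0)(0)$. It equals $1$ at $s=0$, so some $\phi=\Pi_ze_0$ has $\phi(0)\ne0$.

Take $\epsilon=N^{-c_4}$, $\ell=\lceil\epsilon^{-2}\rceil$, and $I=[x,x+\ell)$ with $5N\le x<6N$. By Lemma 3(b), we can choose $c_4<1/4$, depending only on $\tau$, so that the average of $\|G_I1_I\|^2$ over $x$ is at least $\ell/(4\epsilon)$ for large $N$.

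Put $\varphi=F(1-Q_N)\phi$. Since $\sum_{|m|\le N}|m\phi_m|=O(N^{1/2})$, (3) gives
$$(K\varphi)_n=-ik\hat V(x)\varphi(0)+O(N^{-\alpha-1/2})\qquad(n\in I).$$
Apply (7) to $Q_N\phi$, using $\|G_IX_I\|\le C/\epsilon$. Square and average over $x$. With constants depending on $\phi$,
$$c\,\ell\,\epsilon^{-1}N^{-2\alpha}\le C\ell N^{-1}\|Q_N\phi\|^2+C\ell\,\epsilon^{-2}N^{-2\alpha-1}.$$
The last term is negligible, so $\|Q_N\phi\|^2\ge cN^{1-2\alpha+c_4}$. Finite energy requires $\|Q_N\phi\|^2=O(N^{-2})$. This is a contradiction for $\alpha<\alpha_0=(3+c_4)/2$. ∎

## VI. Conclusions

The tails of Floquet states in the nonanalytic rotor are governed by distant resonances. For Diophantine periods and almost every quasi-momentum, the states that do not vanish at the singularity have tail weight $N^{2-2\alpha+o(1)}$ at every kick strength. The threshold for finite energy is $\alpha=2$, and below it the time-averaged energy grows at least as $t^{4-2\alpha-o(1)}$. This agrees with the growth seen in [5] at $\alpha=1.52$ and $1.60$, which the envelope $|n|^{-2\alpha}$ does not explain.

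Three questions are not settled here. The first is the endpoint $\alpha=2$. The second is a matching upper bound on $E(t)$. The third is the full range $3/2<\alpha<2$ at the single value $b=0$, where Theorem 4 covers only an interval above $3/2$.
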